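# The number of crystallographic groups: a proof of Schwarzenberger's conjecture

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $\mathcal S(n)$ be the number of isomorphism classes of $n$-dimensional crystallographic groups. Let $\mathcal Z(n)$ and $\mathcal Q(n)$ be the numbers of conjugacy classes of finite subgroups of $GL_n(\mathbb Z)$ and $GL_n(\mathbb Q)$, the arithmetic and geometric crystal classes. For $n=3$ these numbers are $219$, $73$ and $32$.

Bieberbach proved that $\mathcal S(n)$ is finite, answering part of Hilbert's 18th problem. Buser [Bu] proved $\mathcal S(n)\le \exp\exp(4n^2)$, the best published upper bound I know. Schwarzenberger [Sc] showed that $\mathcal S(n)$ grows at least like $2^{n^2}$ and conjectured that this is the true growth rate. Burde's survey [B, §2] records both bounds and lists the conjecture as open. The standard construction gives $2^{n^2-O(n\log n)}$ groups, so we read the conjecture as $\log_2\mathcal S(n)\sim n^2$.

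We prove the conjecture with a power-saving error term, and determine the other two growth rates as well.

**Theorem.** With $\delta=1/250$,
$$\log_2\mathcal S(n)=n^2+O(n^{2-\delta}),$$
$$\log_2\mathcal Z(n)=\tfrac12n^2+O(n^{2-\delta}),\qquad \log_2\mathcal Q(n)=\tfrac14n^2+O(n^{2-\delta}).$$

The starting point is the symmetric criticality argument of Cantarella, Ellis, Fu and Mastin [CEFM]. The thickness of a knot is a minimum, so its first variation is superlinear. Averaging over a symmetry group then shows that an optimizer among symmetric configurations is critical for all variations.

We apply this argument to a thickness for lattices. It gives an invariant metric with no dense sublattices, and through that metric we obtain estimates that hold at all primes simultaneously (§3). The other main ingredient is a structure theorem for arbitrary finite groups (§5), which reduces the count to counting subgroups of abelian groups.

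The analogous problem for subgroups of $S_n$, Pyber's conjecture, was solved by Roney-Dougal and Tracey [RT] by a different method. We do not use their theorem.

## 2. Conventions and quoted results

Logarithms are to base 2, and $n$ is large. All implied constants are absolute. We use three abbreviations:

- **few** means $O(n^{0.99}\log n)$;
- **small** means $2^{O(n^{0.1})}$;
- **negligible** means $2^{O(n^{1.996})}$.

Thus there are negligibly many ways to choose few elements from a set of size $2^{O(n\log n)}$. A *$G$-lattice* is a free abelian group of finite rank with an action of the finite group $G$.

We use the following results.

**(F1)** (Minkowski; see [Se].) A finite subgroup of $GL_m(\mathbb Q)$ has order $2^{O(m\log 2m)}$, with all prime factors at most $m+1$. A finite $p$-subgroup embeds in $C_p\wr S_{\lfloor m/(p-1)\rfloor}$. It therefore has order at most $p^{mp/(p-1)^2}$, exponent at most $2m$ and derived length at most $\log 2m$.

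If $\prod p^{a_p}$ is the order of an element, then $\sum\varphi(p^{a_p})\le m+1$. Such an order has $O(\sqrt m)$ distinct prime factors and is $2^{O(\sqrt m\log 2m)}$.

**(F2)** [Ba] If all nonzero vectors in the dual of a Euclidean lattice of rank $m$ have length at least 1, then the lattice has $m$ independent vectors of length at most $m$.

**(F3)** [KP] Abelian sections of $p$-subgroups of $S_m$ have order at most $p^{m/p}$.

**(F4)** (Pálfy–Wolf; see [MW, §3].) A finite solvable group $X$ satisfies $|X|\le|F(X)|^4$, where $F(X)$ is the Fitting subgroup.

**(F5)** These facts depend on the classification of finite simple groups. There are at most two simple groups of each order. A nonabelian finite simple group $S$ is 2-generated, and $|\mathrm{Out}\,S|=O(\log|S|)$. It has a set of at most 7 generators with Cayley diameter $O(\log|S|)$ [BKL]. Every finite $S$-module $U$ satisfies $|H^2(S,U)|\le|U|^{18}$ [GKKL, Theorem B].

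**(F6)** A group of order $p^a$ has at most $4p^{j(a-j)}$ subgroups of order $p^j$ (see [RT, §2]).

**(F7)** [CF] For $\epsilon\in\{0,1\}$, every 2-subgroup of $GL_{2j+\epsilon}(\mathbb F_3)$ embeds in $(SD_{16}\wr S_j)\times C_2^\epsilon$.

## 3. Symmetric criticality for lattices

Write $\operatorname{vol}U$ for the covolume of a lattice in its real span, with $\operatorname{vol}0=1$. A Euclidean lattice $M$ is *semistable* if $\operatorname{vol}M=1$ and $\operatorname{vol}U\ge1$ for all sublattices $U$. Duals and orthogonal sums of semistable lattices are semistable.

The next proposition can also be derived from the Stuhler–Grayson filtration [G]. Our proof follows the scheme of [CEFM].

**Proposition 1.** Every $G$-lattice $M$ has a $G$-invariant semistable inner product.

*Proof.* Let $m$ be the rank of $M$. For an inner product $q$ with $\operatorname{vol}_qM=1$, define the thickness
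$$\tau(q)=\min_U\frac{\ln\operatorname{vol}_qU}{\operatorname{rk}U}\le0,$$
where $U$ runs over the nonzero primitive sublattices. Call the minimizers *active*.

Locally only finitely many $U$ matter, so $\tau$ is continuous. For traceless self-adjoint $\xi$, its right derivative along $q(e^{t\xi}\cdot,e^{t\xi}\cdot)$ is
$$\partial_\xi\tau=\min_{U\text{ active}}\frac{\operatorname{tr}(\xi P_U)}{\operatorname{rk}U},$$
where $P_U$ is orthogonal projection. This is superlinear in $\xi$.

*A symmetric maximizer exists.* Take a maximizing sequence of invariant forms $q_k$. Their minima on $M\setminus\{0\}$ are bounded below. By Mahler's criterion, after passing to a subsequence, $h_k^*q_k$ converges for some $h_k\in GL(M)$. For $g\in G$, the integer matrices $h_k^{-1}gh_k$ preserve these forms and so are bounded. We may assume they are independent of $k$. Then $h_kh_1^{-1}$ centralizes $G$, and $(h_kh_1^{-1})^*q_k$ converges to an invariant maximizer $q$.

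*It is critical.* Suppose $\partial_\xi\tau>0$. The average $\xi^G$ of the operators $g\xi g^{-1}$ is an invariant variation, and superlinearity gives $\partial_{\xi^G}\tau\ge\partial_\xi\tau>0$. This contradicts maximality.

*It is semistable.* The inequality $\operatorname{vol}(U\cap U')\operatorname{vol}(U+U')\le\operatorname{vol}U\operatorname{vol}U'$ shows that the saturation of a sum of active sublattices is active. If $\tau<0$, then $M$ is not active, so the active sublattices span a proper subspace $W$. Then $\xi=P_W-(\dim W/m)I$ has $\partial_\xi\tau>0$. Hence $\tau=0$. ∎

**Lemma 2.** Let $M$ be semistable of rank $m$, and let $\lambda_1,\dots,\lambda_k\in\operatorname{End}M$ have operator norm at most $c$, where $c\ge1$. Their common kernel $X$ in $M_{\mathbb R}/M$ has at most $c^m$ components. In particular, every $G$-lattice $M$ of rank $m$ satisfies
$$|H^1(G,M)|=\big|\pi_0\big((M_{\mathbb R}/M)^G\big)\big|\le2^m.\tag{1}$$

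*Proof.* Let $V_i\subseteq M_{\mathbb R}$ be the common kernel of $\lambda_1,\dots,\lambda_i$, with $V_0=M_{\mathbb R}$. Put $M_i=M\cap V_i$, $\mathbb T_i=V_i/M_i$ and $X_i=X\cap\mathbb T_i$. Then $X_k=\mathbb T_k$ is connected.

The group $X_{i-1}/X_i$ embeds in the kernel of $\lambda_i:\mathbb T_{i-1}/\mathbb T_i\to\mathbb T_0$. By semistability, this kernel has order
$$[M\cap\lambda_iV_{i-1}:\lambda_iM_{i-1}]\le\operatorname{vol}(\lambda_iM_{i-1})\le c^{\dim V_{i-1}-\dim V_i}\,\frac{\operatorname{vol}M_{i-1}}{\operatorname{vol}M_i}.$$
The product telescopes to at most $c^m$. For (1), use Proposition 1 and the operators $g-1$. ∎

**Lemma 3.** Let $V$ be a $\mathbb QG$-module of dimension $m$ in which each irreducible has multiplicity at most $\mu$. There is a list of $2^{O(\mu m\log2m)}$ pairs of full $G$-lattices $L^-\subseteq L^+$ in $V$, with $[L^+:L^-]\le m^{6m}$, such that every full $G$-lattice is carried by $\operatorname{Aut}_GV$ to one lying between the members of a pair.

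*Proof.* We may assume $G$ acts faithfully. Give a lattice $L$ the metric of Proposition 1. By (F2), both $L$ and $L^*$ have $m$ independent vectors of length at most $m$.

The module $V$ has $\mu$ generators, and generation is guaranteed by the nonvanishing of a suitable nonzero determinant of degree $m$. Using coefficients in $\{0,\dots,m\}$, we therefore find module generators $v_1,\dots,v_\mu\in L$ of $V$ and $w_1,\dots,w_\mu\in L^*$ of $V^*$, all of length at most $m^3$. Put
$$L^-=\sum\mathbb ZG\,v_i,\qquad L^+=\Big(\sum\mathbb ZG\,w_j\Big)^*.$$
Hadamard's inequality gives the index bound.

The integers $w_j(gv_i)$ determine all $\mathbb QG$-linear relations among the $v_i$. They therefore determine the system $(v_i,w_j)$ up to $\operatorname{Aut}_GV$. They have absolute value at most $m^6$, so they are determined by their residues modulo a fixed prime $p\in(2m^6,4m^6]$.

Since $p\nmid|G|$, the module $L/pL$ depends up to isomorphism only on $V$. The residues are determined by $\mu$ vectors in this module and $\mu$ in its dual. This gives at most $p^{2\mu m}$ possibilities. ∎

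**Lemma 4.** A $\mathbb QG$-module of dimension $m$ contains at most $2^{m^2/2+O(m)}$ isomorphism classes of full $G$-lattices.

*Proof.* First let $V$ be irreducible of large dimension $e$. We prove the bound $2^{e^2/4+o(e^2)}$, uniformly in $G$. Fix $g_1,\dots,g_e\in G$ that are linearly independent in $\operatorname{End}V$.

Suppose we have specified a full $G$-lattice $M\subseteq L$ and a set $X\subseteq V/M$ containing $L/M$, with $|X|\le2^{\beta e}$. Choose an integer $\ell$. As long as some element of $L/M$ generates a submodule of order greater than $2^\ell$, specify that element and enlarge $M$ by the submodule. This costs $O(\beta^2e^2/\ell)$ bits. Afterwards, for every $x\in L/M$, the abelian group $\mathbb ZG\,x$ has at most $2^{\ell^2}$ endomorphisms.

If $\lambda\in\mathbb ZG$ is nonzero on $V$, then the operators $\lambda g$, $g\in G$, have no common kernel on $V$, by irreducibility. If $\lambda$ is moreover a signed sum of at most $k$ group elements, Proposition 1 and Lemma 2 give
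$$\#\{x\in V/M:\ \lambda\,\mathbb ZG\,x=0\}\le k^e.\tag{2}$$

By Lemma 3 we can start with $\beta=O(\log e)$, at a cost of $O(e\log e)$ bits. We run the procedure twice.

1. Take $\ell=\lceil\log^3e\rceil$ and $k=\ell^2+1$. For each $x\in L/M$, two subset sums of $g_1,\dots,g_k$ agree on $\mathbb ZG\,x$. By (2), $L/M$ lies in a known set of size at most $3^kk^e$. So now $\beta=O(\log\log e)$.
2. Take $\ell=\lceil(\log\log e)^3\rceil$. Then $2^{\ell^2}<e$, so two of the $g_i$ agree on $\mathbb ZG\,x$. Now $L/M$ lies in a known set $X$ of size at most $e^22^e$.

Both rounds cost $o(e^2)$ bits.

A group of order $b$ has at least $(b/2)^r$ generating $r$-tuples, where $r=\lfloor\log b\rfloor$. So $X$ contains at most $(2|X|/b)^r\le2^{(\log2|X|)^2/4}$ subgroups of order $b$. Summing over $b$ proves the claim. In particular, the number of classes is $2^{e^2/2+O(1)}$ for every $e$.

In general, filter $V$ with irreducible quotients of dimensions $e_i$. A lattice is determined by its successive quotients and extension classes. For lattices, $\operatorname{Ext}^1_{\mathbb ZG}(A,B)=H^1(G,\operatorname{Hom}(A,B))$. By (1), the extensions contribute at most $2^{\sum_{i<j}e_ie_j}$. ∎

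## 4. Finite rational linear groups

**Lemma 5.** If a finite group acts linearly on an $m$-dimensional real space, then some set of at most $\log m+1$ elements has the same fixed space as the whole group.

*Proof.* We may assume the action is orthogonal with no nonzero fixed vector. For a subspace $W$, the average of $\operatorname{tr}(P_Wg)$ is zero. Also $\operatorname{tr}(P_Wg)\ge2\dim(W\cap\operatorname{Fix}g)-\dim W$. So some $g$ has $\dim(W\cap\operatorname{Fix}g)\le\frac12\dim W$. Iterate. ∎

**Lemma 6.**

(a) If $O\le GL_v(\mathbb Q)$ is nilpotent of odd order, then its Sylow subgroups embed in groups $GL_{m_p}(\mathbb Q)$ with $\sum m_p\le v$.

(b) If $R\le GL_u(\mathbb Q)$ is finite and nilpotent, there is an integer $v\in[0,u]$ such that every abelian section of $R$ has 2-part of order at most $2^{u-v/4}$ and odd part of order at most $3^{v/2}$.

*Proof.* (a) A rational irreducible constituent of dimension $e$ contains all Galois conjugates of some complex irreducible character $\bigotimes\chi_p$. Hence $e\ge\prod e_p$, where $e_p=\chi_p(1)[\mathbb Q(\chi_p):\mathbb Q]$. Odd $p$-groups have Schur index 1, so $O_p/\ker\chi_p$ embeds in $GL_{e_p}(\mathbb Q)$. The nontrivial $\chi_p$ have $e_p\ge2$, so their $e_p$ sum to at most $e$. Add over the constituents.

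(b) Write $R=P\times O$, with $P$ the Sylow 2-subgroup. Let $v$ be the codimension of the fixed space of $O$. By (F1) and (F3), abelian sections of $p$-subgroups of $GL_m(\mathbb Q)$ have order at most $p^{m/(p-1)}$. With (a), this gives the bound for the odd part. It also gives the bound $2^{u-v}$ for the image of $P$ on the fixed space of $O$.

On the invariant complement, write the character of $R$ as $\sum_{\chi\ne1}\psi_\chi\otimes\chi$, with $\chi\in\operatorname{Irr}O$. Galois invariance shows that $\psi_\chi=\psi_{\bar\chi}$ is rational-valued. As $|O|$ is odd, $\chi\ne\bar\chi$. So the character of $P$ on the complement is twice a rational-valued character of degree $v/2$.

Reduction modulo 3 therefore embeds this image of $P$ in $GL_{v/2}(\mathbb F_3)$. Write $v/2=2j+\epsilon$ and apply (F7). The group $SD_{16}\wr S_j$ has a normal subgroup $C_2^j$ with quotient $D_8\wr S_j\le S_{4j}$. The maximal order of an abelian section is submultiplicative in extensions. By (F3), it is at most $2^{3j+\epsilon}\le2^{3v/4}$ for this image, and hence at most $2^{u-v/4}$ for $P$. ∎

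**Lemma 7.** If a finite group $G\le GL_n(\mathbb Q)$ has few generators and $M$ is a $G$-lattice of rank at most $n$, then $|H^2(G,M)|$ is negligible.

*Proof.* Put $\mathbb T=M_{\mathbb R}/M$, so that $H^2(G,M)=H^1(G,\mathbb T)$. Put $y=n^{0.005}$.

*Primes $p\le y$.* If $G$ has $d$ generators, the $p$-rank is at most $dn$, because $H^1(G,\mathbb T[p])$ maps onto $H^1(G,\mathbb T)[p]$. It remains to bound the exponent.

Let $B$ be abelian of exponent dividing $r$, acting on a lattice $U$ of rank at most $n$. Put $k=\lceil\log n\rceil+2$. By Lemma 5, some subgroup $B_0$ of order dividing $r^{k-1}$ has the same fixed space as $B$. Its norm element vanishes on $U/U^B$ and acts as $|B_0|$ on cohomology. Also, $r$ kills $H^1(B,U^B)$ and $H^2(B,U^B)$. So $r^k$ kills $H^1(B,U)$ and $H^2(B,U)$.

Let $P$ be a Sylow $p$-subgroup of $G$, with exponent $r$ and derived length $l$. Apply the Hochschild–Serre spectral sequence to the last nontrivial term of its derived series. By induction, $r^{2kl}$ kills $H^2(P,M)$. By (F1), this number is $2^{O(\log^3n)}$. The primes $p\le y$ thus contribute $2^{O(ydn\log^3n)}$, which is negligible.

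*Primes $p>y$.* Take a composition series $(G_j)$ with factors $S_j=G_j/G_{j-1}$. By inflation–restriction, $|H^1(G,\mathbb T)|$ divides $\prod_j|H^1(S_j,\mathbb T^{G_{j-1}})|$.

Each factor is $2^{O(n\log n)}$. To see this, write $S=S_j$ and $X=\mathbb T^{G_{j-1}}$, with identity component $X^0$. By (1), $|X/X^0|\le2^n$, so $|H^1(S,X/X^0)|\le4^n$. By (F1) and (F5), $S$ has a presentation with 7 generators and relators of length $n^{O(1)}$. Thus $Z^1(S,X^0)$ is the common kernel in $(X^0)^7$ of operators of norm $n^{O(1)}$, in the metric of Proposition 1. Its component group is $H^1(S,X^0)$, and Lemma 2 gives the bound.

Only the $S_j$ whose orders have a prime factor greater than $y$ matter. Let $c$ be their number. Then $G$ has a solvable subgroup whose order has at least $c$ prime factors greater than $y$, counted with multiplicity. Indeed, take a minimal normal subgroup $N$ and a Sylow subgroup $P$ of $N$ for its largest prime. By the Frattini argument, $N_G(P)/P$ maps onto $G/N$. Apply induction to $N_G(P)/P$ and take the preimage.

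Passing to a Hall subgroup gives a solvable group $O$ with $|O|\ge2^c$ and all prime factors greater than $y$. By (F4), Lemma 6(a) and (F1), $c=O(n\log y/y)$. So the primes $p>y$ also contribute a negligible factor. ∎

**Lemma 8.**

(a) A group with few generators has negligibly many normal subgroups of small index.

(b) There is a negligible list of finite subgroups of $GL_n(\mathbb Q)$ such that every finite subgroup is conjugate into one of them.

*Proof.* There are $b^{O(c^2)}$ groups of order at most $b$ and composition length at most $c$. Indeed, to extend such a group $N$ by a simple group $S$, there are at most $2b$ choices of $S$. There are at most $|\operatorname{Aut}N|^2\le b^{4c}$ outer actions, and at most $|H^2(S,Z(N))|\le b^{18}$ extensions for each.

Part (a) follows by counting homomorphisms to groups of small order.

For (b), every finite subgroup is conjugate into a product $\prod P_i\wr S_{m_i}$, where $P_i\le GL_{e_i}(\mathbb Q)$ is finite, irreducible and primitive, and $\sum e_im_i=n$. A group $P$ has at most $|P|$ irreducible rational representations. So it suffices to show that a primitive $P\le GL_e(\mathbb Q)$ has composition length $O(\log^22e)$. The list then has size $2^{O(n\log^5n)}$.

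This is the standard analysis of primitive groups. By Clifford's theorem, every complex irreducible constituent of a normal subgroup is faithful. A maximal abelian normal subgroup $Z$ is therefore cyclic, with $\varphi(|Z|)\le e$. Its centralizer $P_0$ has index at most $e$.

The Fitting subgroup $F$ of $P_0$ has centre $Z$. It has class at most 2, since otherwise the penultimate nontrivial term of its lower central series would enlarge $Z$. Hence $|F:Z|\le e^2$. Let $S_1,\dots,S_k$ be the simple quotients of the components of $P_0$. Tensor decomposition gives $2^k\le e$. The generalized Fitting subgroup contains its own centralizer, so
$$|P|\le e\,|Z|\,|\operatorname{Aut}F|\,k!\prod|\operatorname{Aut}S_i|\le2^{O(\log^22e)}\prod|S_i|.$$
This bounds the composition length as required. ∎

## 5. Reduction to abelian groups

The following proposition is modelled on Schlichting's theorem on commensurable subgroups (see [BL]) and P. M. Neumann's theorem on commuting probability [N]. We need quantitative bounds, so we prove it directly.

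**Proposition 9.** Let $H$ be a finite group and $\ell\ge1$ an integer. There are a normal subgroup $H_1$ of index $2^{O(\ell^8)}$ and a subgroup with at most $\ell^{-1}\log|H|+O(\ell^5)$ generators that contains $[H_1,H_1]$.

*Proof.* Choose $S\subseteq H$ maximizing $\log|\langle S\rangle|-\ell|S|$, and put $T=\langle S\rangle$. Then $|S|\le\ell^{-1}\log|H|$, and
$$|\langle T,x_1,\dots,x_k\rangle:T|\le2^{\ell k}\quad\text{for all }x_1,\dots,x_k\in H.\tag{3}$$

*Step 1: a normal subgroup.* For uniformly random $z\in H$, let $J=T\cap T^z$. By (3), $|T:J|\le2^\ell$. Call $M\le T$ *popular* if $\Pr(J\le M)\ge\frac12$. Let $I$ be the intersection of the popular subgroups.

Write $I$ as an irredundant intersection of $r$ popular subgroups. Some $J$ lies in at least half of them, so $r/2\le\ell$. Hence $|T:I|\le2^{2\ell^2}$.

Take independent $z_1,\dots,z_m$, where $m=\ell^2+2$, with corresponding groups $J_i$. The group $J_1$ has at most $2^{\ell^2}$ overgroups in $T$. By a union bound, $\langle J_1,\dots,J_m\rangle$ is popular with probability at least $\frac12$. So $U=\langle T^{z_1},\dots,T^{z_m}\rangle$ contains $I$ with probability at least $\frac12$. The law of $U$ is conjugation invariant, so the same holds for each conjugate of $I$.

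Write the normal closure of $I$ irredundantly as $N=\langle I^{g_1},\dots,I^{g_t}\rangle$. Some $U$ contains at least half of these conjugates. Therefore
$$2^{t/2-1}|I|\le|U|\le2^{\ell m}|T|,$$
and $t=O(\ell^3)$. We have $N\le\langle T,g_1,\dots,g_t\rangle$. By (3), in $K=H/N$,
$$\text{every $k$-generated subgroup has order at most }2^{\ell k+2\ell^2}.\tag{4}$$

*Step 2: many elements of $K$ have bounded class size.* Put $k=3\ell$, and take independent uniform $x_1,\dots,x_k,y_1,\dots,y_k\in K$. Consider the $2^{k^2}$ formal words
$$x_1f_1x_2f_2\cdots x_kf_k,$$
where each $f_i$ is a subproduct of $y_1\cdots y_k$. By (4), two independently chosen words have the same value with probability at least $2^{-8\ell^2}$.

For two distinct words, let $j$ be the last index with $f_j\ne f_j'$ formally. The element $w=f_jf_j'^{-1}$ is uniform in $K$, since some $y_i$ occurs in it exactly once. Equality of the two values prescribes $x_jwx_j^{-1}$ in terms of the other variables. Hence
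$$\mathbb E_w\,|w^K|^{-1}\ge2^{-8\ell^2}-2^{-9\ell^2}\ge2^{-9\ell^2}.$$
With $R=9\ell^2+1$, the symmetric set $X=\{x:|x^K|\le2^R\}$ thus has density at least $2^{-R}$.

For $x\in X$, apply Lemma 5 to the permutation representation on $x^K$. It gives at most $R+1$ elements generating a subgroup transitive on this class. By (4), the normal closure $M(x)$ of $x$ has order $2^{O(\ell^3)}$. Its centralizer therefore has index $2^{O(\ell^6)}$.

*Step 3: an almost abelian subgroup.* Put $q=2R+1$, and now take $x_1,\dots,x_q$ independent and uniform in $X$. Convolution with the uniform measure on $X$ is self-adjoint and fixes constants. Its $2R$-th power is positive semidefinite. Pairing that power with $1_X$ gives
$$\Pr(x_1\cdots x_q\in X)\ge|X|/|K|\ge2^{-R}.$$

Define normal subgroups
$$W_j=\prod_{i\ne j}M(x_i),\qquad K_j=C_K(W_j),\qquad Z_j=\{x:[x,K_j]\le W_j\}.$$
Suppose $x_j\notin Z_j$ for every $j$. Choose $c_j\in K_j$ with $[x_j,c_j]\notin W_j$, and conjugate $x_1\cdots x_q$ by a subproduct of $c_1\cdots c_q$. Modulo $W_j$, the result is $x_j^{c_j}$ or $x_j$, according as $c_j$ is used or not. This gives $2^q$ distinct conjugates, so $x_1\cdots x_q\notin X$.

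Consequently $\Pr(x_j\in Z_j)\ge2^{-R}/q$ for some $j$. Since $x_j$ is independent of $Z_j$, some outcome has $|K:Z_j|\le q4^R$. For that outcome, $Z_j\cap K_j$ has index $2^{O(\ell^8)}$. Its commutator subgroup lies in $W_j$, which has order $2^{O(\ell^5)}$.

Let $H_1$ be the preimage of $Z_j\cap K_j$. Then $[H_1,H_1]$ lies in the subgroup generated by $S$, the $g_i$, and lifts of $O(\ell^5)$ generators of $W_j$. ∎

**Lemma 10.** Let $D$ be a nilpotent section of a finite subgroup of $GL_n(\mathbb Q)$. There is a negligible list of abelian sections $Z/W$ of $D$, with $\log|W|=O(n^{0.6})$, such that every abelian subgroup $A\le D$ lies in one of the groups $Z$.

*Proof.* Put $t=\lceil n^{0.99}\rceil$, $h=\lceil n^{0.02}\rceil$ and $q=16h$. Take independent uniform $a_1,a_2,\ldots\in A$. Let
$$C_j=C_D(a_1,\dots,a_j),\qquad\Delta_j=\mathbb E\log|C_j:C_{j+1}|.$$
The $\Delta_j$ are nonincreasing with sum $O(n\log n)$, so $\Delta_t\le h$. Hence some $j\in[t,2t]$ has $\Delta_j-\Delta_{j+q}\le qh/t$.

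Put $C=C_j$ and $b_i=a_{j+i}$. The random variable
$$\eta=\sum_{i=1}^q\log\frac{|b_i^C|}{|b_i^{C_{j+i-1}}|}$$
has mean at most $q^2h/t=o(1)$. Each ratio is an integer, because $C$ is a direct product of $p$-groups. Thus $\eta=0$ or $\eta\ge1$.

By Markov's inequality we can fix $a_1,\dots,a_j$ so that, conditionally, $\mathbb E\log|b_1^C|\le3h$ and $\eta=0$ with probability $1-o(1)$. When $\eta=0$, the group $C$ is transitive on $b_1^C\times\dots\times b_q^C$.

In that event $b_1$ centralizes $b_2^C$. A subgroup of $A$ containing more than half of $A$ is all of $A$. Applying this first to $b_1$ and then to $b_2$ shows that $A$ commutes with all its $C$-conjugates. So the normal closure of $A$ in $C$ is abelian, and it contains $W=[A,C]\trianglelefteq C$.

We claim that $W$ has at most $q$ generators. Suppose not, and reveal the $b_i$ in order. When possible, choose $d_i=[b_i,c_i]\notin\langle d_1,\dots,d_{i-1}\rangle$ with $c_i\in C$. Otherwise put $d_i=1$.

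The values of $b_i$ for which the choice is impossible form a proper subgroup of $A$. So with probability $1-o(1)$ there are at least $q/4$ successes, and then the product set $b_1^C\cdots b_q^C$ has at least $2^{q/4}$ elements. When $\eta=0$, this set is the class of $b_1\cdots b_q$, which is a uniform element of $A$. Thus $3h\ge(4-o(1))h$, a contradiction.

By (F1), $\log|W|=O(q\sqrt n\log n)=O(n^{0.6})$. Let $Z/W$ be the centre of $C/W$. Then $A\le Z$, and the section $Z/W$ is specified by few elements of $D$. ∎

## 6. The upper bounds

By the Bieberbach–Zassenhaus description, a crystallographic group is isomorphic to a subgroup $\Gamma\le V\rtimes G$ projecting onto $G$. Here $V=\mathbb Q^n$, the group $G\le GL(V)$ is finite, and $L=\Gamma\cap V$ is a full lattice. We may assume that $G\le E$ for a group $E$ from the list in Lemma 8(b). Bars will denote linear parts.

### The structure of $\Gamma$

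Write $V=V_h\oplus V_l$, where $V_h$ is the sum of the isotypic components of multiplicity greater than $n^{0.99}$. The image of $G$ on $V_h$ has a faithful rational representation of dimension at most $n^{0.01}$, so it has small order.

By Lemma 3, we may assume that the projection of $L$ to $V_l$ lies between a pair $L^-\subseteq L^+$ from a negligible list depending only on $G$. Let $\Lambda$ consist of the vectors of $L$ that project into $L^-$. Then $\Lambda\trianglelefteq\Gamma$ and $\log|\Gamma/\Lambda|=O(n\log n)$.

Apply Proposition 9 to $\Gamma/\Lambda$ with $\ell=\lceil n^{0.01}\rceil$. We obtain subgroups $\Gamma_1$ and $T$ containing $\Lambda$, such that $\Gamma_1$ is normal of small index, $T/\Lambda$ has few generators, and $[\Gamma_1,\Gamma_1]\le T$. Shrinking $\Gamma_1$ by a small index, we may assume that $G_1=\bar\Gamma_1$ acts trivially on $V_h$.

By Lemma 5, after adding $O(n^{0.1})$ generators to $T$ we may also assume
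$$\Gamma=T\Gamma_1,\qquad V^{\bar N}=V^{G_1},\quad\text{where }N=T\cap\Gamma_1.$$
The group $N$ is normal in $\Gamma$ and has small index in $T$. The quotient $A=G_1/\bar N$ is abelian.

Put $V_0=V^{G_1}$, and let $V_1\subseteq V_l$ be its unique $G_1$-invariant complement. Both are $G$-invariant. Write
$$s=\dim V_0,\qquad u=\dim V_1=n-s,\qquad\theta=\log3.$$

We now specify $\Gamma$ in four steps. We fix in advance the dimensions and the orders of the finite groups that occur, which costs a negligible factor. Negligible factors are omitted from the counts below.

### Step 1: the point group

There are negligibly many choices of $E$, $\bar T$ and $\bar N$, by Lemma 8. They determine $V_0$.

Take $Q\le G_1$ minimal with $Q\bar N=G_1$. Then $Q\cap\bar N$ lies in the Frattini subgroup of $Q$, so $Q$ is nilpotent. By (F1), its order has $O(\sqrt n)$ distinct prime factors.

For each such prime $p$, let $B_p\subseteq\operatorname{End}V$ be the $\mathbb Q$-algebra spanned by the Sylow subgroup $Q_p$. Lemma 5 for the conjugation action, together with the double centralizer theorem, shows that $O(\log n)$ elements of $Q_p$ generate $B_p$.

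Consider the group of elements of $E\cap B_p$ that normalize $\bar N$ and fix $V_0$ pointwise. Choose a Sylow $p$-subgroup $R_p$ of it containing $Q_p$. The algebras $B_p$ commute with one another, so $R=\prod R_p$ is nilpotent. It acts faithfully on $V/V_0$, and there are negligibly many choices for it.

Apply Lemma 10 to $A\le R\bar N/\bar N$, and choose a section $Z/W$ with $A\le Z$. Let the 2-part and odd part of $Z/W$ have orders $2^\alpha$ and $2^{\alpha'}$. Let those of $AW/W$ have orders $2^\kappa$ and $2^{\kappa'}$. By Lemma 6(b), for some $v\in[0,u]$,
$$\kappa\le\alpha\le u-v/4,\qquad\kappa'\le\alpha'\le\theta v/2.\tag{5}$$

By (F6), there are at most $2^{\Phi_1}$ choices for $AW/W$, where
$$\Phi_1=\kappa(\alpha-\kappa)+\kappa'(\alpha'-\kappa')/\theta.$$
Choosing $A\cap W$ and lifting $O(n)$ generators costs $|W|^{O(n)}$, which is negligible. This determines $A$, $G_1$ and $G=\bar TG_1$.

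### Step 2: the images of $T$ and $N$

Tildes denote images in $V_1\rtimes G$. Choose the pair $L^\pm$, and let $M^\pm$ be its projections to $V_1$. The group $\tilde T$ is generated by $M^-$ and few other elements. Choose their linear parts.

The group $\tilde TM^+$ has translation lattice $M^+$. Up to conjugation by a translation, it is determined by a class in
$$H^1(\bar T,V_1/M^+)=H^2(\bar T,M^+).$$
By Lemma 7, after conjugating $\Gamma$ by a translation, there are negligibly many possibilities for $\tilde TM^+$.

Each generator of $\tilde T$ now has at most $[M^+:M^-]=2^{O(n\log n)}$ possibilities modulo $M^-$. So there are negligibly many choices for $\tilde T$. By Lemma 8(a) applied to $\tilde T/M^-$, the same holds for $\tilde N$.

### Step 3: the group $\tilde\Gamma$

Put $M=\tilde N\cap V_1$, and define $C$ by $C/M=(V_1/M)^{\bar N}$. Since $V_1^{\bar N}=0$, inequality (1) gives $|C/M|\le2^u$. Every translation normalizing $\tilde N$ lies in $C$. In particular,
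$$M\subseteq L_1:=\tilde\Gamma_1\cap V_1\subseteq C.$$

Let the 2-part and odd part of $C/M$ have orders $2^\phi$ and $2^{\phi'}$, so that $\phi+\phi'\le u$. Let those of $L_1/M$ have orders $2^\rho$ and $2^{\rho'}$. By (F6), there are at most $2^{\Phi_2}$ choices for $L_1$, where
$$\Phi_2=\rho(\phi-\rho)+\rho'(\phi'-\rho')/\theta.$$

Given $L_1$, two candidates for $\tilde\Gamma_1$ differ by a cocycle $G_1\to V_1/L_1$. Both contain and normalize $\tilde N$, so this cocycle vanishes on $\bar N$ and takes values in $F=C/L_1$. Restriction to Sylow subgroups gives
$$|Z^1(A,F)|\le|F|\prod_p|F_p|^{\log_p|A_p|}.$$
Replacing $|A|$ by $|AW/W|$ changes this bound by a negligible factor. So there are at most $2^{\Phi_3}$ choices for $\tilde\Gamma_1$, where
$$\Phi_3=\kappa(\phi-\rho)+\kappa'(\phi'-\rho')/\theta.$$
This determines $\tilde\Gamma=\tilde T\tilde\Gamma_1$.

### Step 4: recovering $\Gamma$

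The kernel of $\Gamma\to\tilde\Gamma$ is $L_0=L\cap V_0$. By Lemma 4, it has at most $2^{s^2/2}$ possible isomorphism types as a $G$-lattice.

The extension class in $H^2(\tilde\Gamma,L_0)$ vanishes on the translation lattice $\tilde L$ of $\tilde\Gamma$, because $L\to\tilde L$ splits as a map of abelian groups. By Hochschild–Serre and (1), the number of such classes is at most
$$|H^1(G,\operatorname{Hom}(\tilde L,L_0))|\cdot|H^2(G,L_0)|\le2^{us}\,|H^2(G,L_0)|.$$

A cocycle $G\to V_0/L_0$ that vanishes on $\bar T$ is determined by its restriction to $G_1$. That restriction is a homomorphism $A\to(\mathbb Q/\mathbb Z)^s$. Hence
$$|H^2(G,L_0)|\le|H^2(\bar T,L_0)|\cdot|A|^s,$$
and the first factor is negligible by Lemma 7. This step therefore contributes at most $2^{\Phi_4+\Phi_5}$ choices, where
$$\Phi_4=s^2/2+us,\qquad\Phi_5=s(\kappa+\kappa').$$

### Adding up

We use $5/8<1/\theta<0.64$.

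**Geometric classes.** These are determined in Step 1. By (5),
$$\Phi_1\le\frac{(u-v/4)^2}{4}+\frac{\theta v^2}{16}\le\frac{u^2}4.$$
The last inequality holds at $v=0$ and $v=u$, and hence throughout by convexity. This proves the upper bound for $\mathcal Q(n)$.

**Arithmetic classes.** Apply the construction to $\Gamma=L\rtimes G$. The lattice $L_1$ has small index in $\tilde L\subseteq M^+$, so there are negligibly many choices for $\tilde L$ once $L_1$ is known. The $G$-lattice $L$ is an extension of $\tilde L$ by $L_0$, giving at most $2^{\Phi_4}$ further choices. Since $\Phi_2\le u^2/4$,
$$\Phi_1+\Phi_2+\Phi_4\le\frac{u^2}2+us+\frac{s^2}2=\frac{n^2}2.$$

**Crystallographic groups.** We must show that $\sum_{i=1}^5\Phi_i\le n^2$. The terms of $\Phi_1+\Phi_2+\Phi_3$ belonging to the prime 2 satisfy
$$\kappa(\alpha-\kappa)+(\kappa+\rho)(\phi-\rho)\le\frac{(\alpha+\phi)^2}4\le\frac{(2u-v/4-\phi')^2}4.$$
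Since $\kappa',\phi'\le u$, the odd terms of $\Phi_2+\Phi_3$ satisfy
$$(\kappa'+\rho')(\phi'-\rho')/\theta\le u\phi'/\theta.$$
By (5),
$$\Phi_4+\Phi_5\le n^2-u^2+s(\kappa'-v/4)-\frac{s^2}2\le n^2-u^2+\frac{(\kappa'-v/4)^2}2.$$
Combining the last square with the odd term of $\Phi_1$, and using $\alpha'\le\theta v/2$, gives
$$\frac{\kappa'(\alpha'-\kappa')}\theta+\frac{(\kappa'-v/4)^2}2\le\frac{\kappa'v}4-\frac{\kappa'^2}8+\frac{v^2}{32}\le\frac{5v^2}{32}.$$
Thus $\sum\Phi_i\le n^2-u^2+\Psi(v,\phi')$, where
$$\Psi(v,\phi')=\frac{(2u-v/4-\phi')^2}4+\frac{u\phi'}\theta+\frac{5v^2}{32}.$$

This function is convex on $[0,u]^2$. Its values at the four corners are
$$u^2,\qquad\tfrac{59}{64}u^2,\qquad\big(\tfrac14+\tfrac1\theta\big)u^2,\qquad\big(\tfrac{19}{64}+\tfrac1\theta\big)u^2.$$
All are at most $u^2$. This proves the upper bound for $\mathcal S(n)$.

## 7. The lower bounds

Put $k=\lfloor n/2\rfloor$. The space $\mathbb F_2^n$ has at least $2^{k(n-k)}$ subspaces of dimension $k$. Regard them as groups $G$ of diagonal sign matrices. Two such groups that are conjugate over $\mathbb Q$ are conjugate by a permutation matrix. Hence $\mathcal Q(n)\ge2^{k(n-k)}/n!$.

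For a second $k$-dimensional subspace $U$, the lattice $L_U=\{x\in\mathbb Z^n:x\bmod2\in U\}$ is $G$-invariant. For almost all pairs $(G,U)$, the coordinate characters of $G$ are distinct and $U$ contains no coordinate vector. An equivalence between two such pairs $(G,L_U)$ permutes the coordinate axes. Each axis meets the lattice in $2\mathbb Z$, so the equivalence is a signed permutation. Hence $\mathcal Z(n)\ge2^{n^2/2-O(n\log n)}$.

The last bound is due to Schwarzenberger. For the full diagonal group $G=\{\pm1\}^n$, the group $H^2(G,\mathbb Z^n)$ has order $2^{n(n-1)}$. The corresponding crystallographic groups are classified by the orbits of the normalizer of $G$ in $GL_n(\mathbb Z)$, which has order $2^nn!$. Hence $\mathcal S(n)\ge2^{n^2-O(n\log n)}$.

This completes the proof of the Theorem. ∎
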